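# Hall algebras of all Hom-finite triangulated categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an associative Hall algebra for every triangulated category with finite Hom sets. No homological finiteness, enhancement, heart or Calabi–Yau structure is assumed. In particular, this solves the problem of defining Hall algebras of even-periodic categories. The algebra has a Cartan part, and we determine exactly when it can be replaced by numerical weights as in Toën's formula. Root categories give Drinfeld doubles, hence whole quantum groups, and we deduce the derived invariance of double Hall algebras for all Ext-finite hereditary categories. For 2-periodic categories the classical limit yields the Peng–Xiao brackets.

## 1. Introduction

### Previous results

Ringel asked for a Hall algebra construction of the whole quantum group. The natural input is the 2-periodic root category, so one needs Hall algebras of triangulated categories. The following cases were known.

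* Toën [To] treated dg categories in which $\operatorname{Hom}(X[i],Y)=0$ for $i\gg0$. Xiao and Xu [XX] removed the enhancement and posed the 2-periodic case as the next problem. Xu and Chen [XC] treated odd periods greater than one.
* Peng and Xiao [PX2] attached to a 2-periodic category over $\mathbb F_q$ a Lie algebra over $\mathbb Z/(q-1)$, but no associative algebra.
* Bridgeland [Br], Gorsky [Go] and Lu–Peng [LP] constructed algebras from a chosen exact model. Zhang [Zh] and Chen–Lu–Ruan [CLR] treated root categories using a chosen hereditary heart.
* Gorsky and Haiden [GH] gave an intrinsic construction for dg categories that are Calabi–Yau of odd dimension. They left the unenhanced case open.

The general even-periodic problem is recorded as open in [FZ] (September 2026).

### Notation

Throughout, $\mathcal C$ is an essentially small triangulated category with finite Hom sets. Fix $q>1$, equal to the size of the ground field if there is one, and put $h(X,Y)=\log_q|\operatorname{Hom}(X,Y)|$. For each $f:X\to Y[1]$ choose a triangle
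$$Y\xrightarrow{i_f}E_f\xrightarrow{p_f}X\xrightarrow{f}Y[1].$$

Let $\mathcal A\supset\mathcal C$ be the abelian category of finitely presented contravariant functors on $\mathcal C$. Let $G=K_0(\mathcal A)$, and let $P$ be the split Grothendieck group of $\mathcal C$. Write $[f]\in G$ for the class of the image of $f$.

The function $h$ gives biadditive pairings on $P\times G$ and $G\times P$. We abbreviate $h(W,[f])$ to $h(W,f)$, and similarly in other expressions. Over $\mathbb F_q$, the numbers $h(W,f)$ and $h(f,W)$ are the ranks of $\operatorname{Hom}(W,f)$ and $\operatorname{Hom}(f,W)$. By Lemma 2.1 there is a homomorphism
$$\theta:G\to P,\qquad \theta[f]=X+Y-E_f .$$

### Results

**Theorem A.** *Let $\mathcal H(\mathcal C)$ be the $\mathbb Q$-vector space with basis $w_{X,\alpha}$, where $X$ runs over isomorphism classes and $\alpha\in G$. The product*
$$w_{X,\alpha}\,w_{Y,\beta}=q^{\,h(\alpha,Y[1])+h(X+\theta\alpha,\beta)}\sum_{f:X\to Y[1]}w_{E_f,\;\alpha+\beta+[f]}$$
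*is associative, with unit $w_{0,0}$.*

This definition involves no choices, but $G$ is large. It can be replaced by a commutative Cartan part governed by $K_0(\mathcal C)$. Put $V=\operatorname{Hom}(K_0(\mathcal C),\mathbb R)$ and $\mathfrak h=V\oplus V$.

**Theorem B.** *There is a biadditive form $\tau:P\times P\to\mathbb R$ such that, for all $f$, the functions*
$$\ell_f(W)=h(f,W[1])-\tau(\theta f,W),\qquad r_f(W)=h(W,f)-\tau(W,\theta f)$$
*belong to $V$. For any such $\tau$ there is an associative real algebra $\mathbf U(\mathcal C)$ with basis $K_\gamma u_X$ $(\gamma\in\mathfrak h)$ and multiplication*
$$K_\gamma K_{\gamma'}=K_{\gamma+\gamma'},\qquad K_{(\lambda,\rho)}u_X=q^{\lambda(X)-\rho(X)}u_XK_{(\lambda,\rho)},$$
$$u_Xu_Y=q^{-\tau(X,Y)}\sum_{f:X\to Y[1]}q^{-\ell_f(E_f)}K_{(\ell_f,r_f)}\,u_{E_f}.$$
*Up to an explicit isomorphism it is independent of $\tau$.*

The form $\tau$ replaces Toën's possibly divergent sum $\sum_{i\ge0}(-1)^ih(X[i],Y)$.

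A *Toën weight* is a function $m$ making the Cartan-free product $u_Xu_Y=\sum_fq^{m(f)}u_{E_f}$ associative octahedron by octahedron. The precise definition is in §5. Put
$$\phi(\alpha,W)=h(\alpha,W[1])-h(W,\alpha).$$

**Theorem C.** *A Toën weight exists if and only if $\phi(\nu,-)=0$ for all $\nu\in\ker\theta$. This holds in each of the following cases:*

1. *every object $X$ has $\operatorname{Hom}(X,X[n])=0$ for at least one $n$;*
2. *$K_0(\mathcal C)$ is a torsion group;*
3. *$\mathcal C$ is $\mathbb F_q$-linear with a Serre functor acting by $-1$ on $K_0(\mathcal C)\otimes\mathbb Q$.*

*It fails for every even-periodic category with nonzero symmetrized Euler form.*

Cases 1, 2 and 3 contain, respectively, the homologically finite, odd-periodic and odd Calabi–Yau categories, with no enhancement required.

**Theorem D.** *Let $\mathcal B$ be an essentially small hereditary abelian $\mathbb F_q$-category with finite $\operatorname{Hom}$ and $\operatorname{Ext}^1$. Let $\mathbf D(\mathcal B)$ be the reduced Drinfeld double of its Hall algebra.*

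1. *$\mathbf U(D^b(\mathcal B)/[2])$ is $\mathbf D(\mathcal B)$ with its Cartan part extended along the map $K_0(\mathcal B)\to\mathfrak h$, $\gamma\mapsto(\tfrac12\langle\gamma,-\rangle,-\tfrac12\langle-,\gamma\rangle)$, where $\langle\,,\rangle$ is the Euler form.*
2. *For any two such categories, every triangle equivalence $D^b(\mathcal B)\to D^b(\mathcal B')$ induces an isomorphism $\mathbf D(\mathcal B)\cong\mathbf D(\mathcal B')$.*

For a Dynkin quiver, $\mathbf D(\mathcal B)$ is the whole quantum group [Xi]. Part 2 is Schiffmann's conjecture. It was proved under additional hypotheses by Cramer [Cr], whose argument was recently corrected by Burban and Perniok [BP].

In §7 we recover the semi-derived Hall algebra of every Hom-finite Frobenius model from $\mathcal H(\mathcal C)$, and we compute the classical limit.

**Credit.** The homomorphism $\theta$ is due to Fedele, Jørgensen and Shah [FJS], following Palu's work on the index; we include a proof. The description of the shift as a third syzygy goes back to Heller [He]. The diagonal morphism of an octahedron is used as in [Hu, XX]. Summing over extensions follows [KS], and recording cancelled summands by invertible elements is modelled on [Br]. The main new ingredient is the reciprocity law in Lemma 2.2.

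## 2. A reciprocity law

We use the following standard facts about Freyd's category $\mathcal A$ [Ne, Ch. 5].

* The inclusion $\mathcal C\subset\mathcal A$ is cohomological, and every cohomological functor on $\mathcal C$ extends to an exact functor on $\mathcal A$. In particular the shift extends to $\mathcal A$.
* Objects of $\mathcal C$ are projective and injective in $\mathcal A$.
* Every object of $\mathcal A$ is the image of a morphism of $\mathcal C$.

It follows that Hom sets in $\mathcal A$ are finite. So $\mathcal A$ is Krull–Schmidt, direct summands cancel, and an object of $\mathcal C$ is determined by its class in $P$. For $f:X\to Y[1]$ with image $I$ there is an exact sequence
$$0\to I[-1]\to Y\to E_f\to X\to I\to0. \tag{2.1}$$

**Lemma 2.1.** *The rule $\theta[f]=X+Y-E_f$ defines a homomorphism $G\to P$ with cokernel $K_0(\mathcal C)$.*

*Proof.* Suppose $0\to I[-1]\to Y'\to E'\to X'\to I\to0$ is also exact, with $X',Y',E'\in\mathcal C$. Schanuel's lemma gives
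$$I[-1]\oplus Y'\oplus E_f\oplus X'\cong I[-1]\oplus Y\oplus E'\oplus X.$$
Cancelling $I[-1]$ shows that $X+Y-E_f$ depends only on $I$.

Now let $I'\subset I=\operatorname{im}c$, where $c:X\to Z[1]$. By projectivity, $I'=\operatorname{im}b$ for some composite $b=cg$ with $g:W\to X$. Put $\delta=i_b[1]\,c$. Since $\ker i_b[1]=I'$, we have $\operatorname{im}\delta\cong I/I'$.

The octahedral axiom for the composite $\delta$ gives a triangle $E_c\to E_\delta\to W\to E_c[1]$ whose last map is $\pm i_c[1]\,b=\pm i_c[1]\,cg=0$. Thus $E_\delta\cong E_c\oplus W$, and
$$(W+Z-E_b)+(X+E_b-E_\delta)=X+Z-E_c .$$
This is additivity on short exact sequences. The cokernel is $K_0(\mathcal C)$ by definition. ∎

The first paragraph also shows that any additive equivalence commuting with $[1]$ preserves the objects $E_f$ up to isomorphism. All our algebras are therefore invariant under such equivalences.

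**Lemma 2.2 (reciprocity).** *For all $\alpha,\beta\in G$,*
$$h(\theta\alpha,\beta)=h(\alpha,(\theta\beta)[1]).$$

*Proof.* We may take $\alpha,\beta$ to be the classes of $I=\operatorname{im}(f:X\to Y[1])$ and $J=\operatorname{im}(g:X'\to Y'[1])$. Sequence (2.1) is a truncated projective resolution. Hence the complex
$$\operatorname{Hom}(X,J)\to\operatorname{Hom}(E_f,J)\to\operatorname{Hom}(Y,J)\to\operatorname{Hom}(I[-1],J)$$
has cohomology $\operatorname{Ext}^i_{\mathcal A}(I,J)$ for $0\le i\le3$. Therefore
$$\sum_{i=0}^3(-1)^i\log_q|\operatorname{Ext}^i_{\mathcal A}(I,J)|=h(\theta\alpha,\beta)-h(I[-1],J).$$
The sequence $0\to J\to Y'[1]\to E_g[1]\to X'[1]\to J[1]\to0$ is a truncated injective resolution. So the same sum equals $h(\alpha,(\theta\beta)[1])-h(I,J[1])$. Finally, $h(I[-1],J)=h(I,J[1])$. ∎

We write $B(\alpha,\beta)$ for the common value in Lemma 2.2.

## 3. Associativity

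Fix $X,Y,Z$. For $a:X\to Y[1]$ and $b:Y\to Z[1]$ put
$$C(a,b)=\{c:E_a\to Z[1]\mid c\,i_a=b\},\qquad D(a,b)=\{d:X\to E_b[1]\mid p_b[1]\,d=a\}.$$
Call $(a,b,c,d)$ an *octahedron* if $c\in C(a,b)$, $d\in D(a,b)$ and $i_b[1]\,c=d\,p_a$.

**Lemma 3.1.**

1. *For every octahedron, $[a]+[c]=[b]+[d]$ and $E_c\cong E_d$.*
2. *Let $S(a,c)$ and $T(b,d)$ take values in a real vector space. Suppose that*
$$q^{-h(a,Z[1])}S(a,c)=q^{-h(X,b)}T(b,d)$$
*for every octahedron. Then $\sum_{a,c}S(a,c)=\sum_{b,d}T(b,d)$, where $c$ and $d$ run over all morphisms $E_a\to Z[1]$ and $X\to E_b[1]$.*

*Proof.* (1) Let $\delta=i_b[1]c=dp_a$. From $\ker i_b[1]=\operatorname{im}b\subset\operatorname{im}c$ we get $[c]=[b]+[\delta]$. From $\ker d\subset\ker a=\operatorname{im}p_a$ we get $[d]=[a]+[\delta]$. This proves the first claim. The second follows because, in $P$,
$$E_c=X+Y+Z-\theta([a]+[c]),\qquad E_d=X+Y+Z-\theta([b]+[d]).$$

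(2) Split both sums according to $(a,b)$. If $b[1]a\ne0$, then $C=C(a,b)$ and $D=D(a,b)$ are both empty.

Otherwise, put $M=\operatorname{Hom}(X,Z[1])$. Then $C$ is a coset of $Mp_a$ and $D$ is a coset of $i_b[1]M$. The kernels of $M\to Mp_a$ and $M\to i_b[1]M$ are $\operatorname{Hom}(\operatorname{im}a,Z[1])$ and $\operatorname{Hom}(X,\operatorname{im}b)$. Thus
$$q^{h(a,Z[1])}|C|=|M|=q^{h(X,b)}|D|.$$

The maps $c\mapsto i_b[1]c$ and $d\mapsto dp_a$ send $C$ and $D$ onto cosets of the same group $i_b[1]Mp_a$, and each has fibres of constant size. These two cosets meet. Indeed, given $c\in C$, axiom TR3 completes $(1_Y,c)$ to a morphism of triangles
$$(1_Y,c,-d):(i_a,p_a,a)\longrightarrow(b,-i_b[1],-p_b[1]),$$
and then $(a,b,c,d)$ is an octahedron.

So the cosets coincide. Over each of their elements $\delta$, the fibres satisfy $q^{h(a,Z[1])}|C_\delta|=q^{h(X,b)}|D_\delta|$. Every pair in $C_\delta\times D_\delta$ gives an octahedron, so the hypothesis yields $\sum_{C_\delta}S=\sum_{D_\delta}T$. ∎

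**Proof of Theorem A.** Put
$$s=h(\alpha,(Y+Z)[1])+h(\beta,Z[1])+h(X,\beta)+h(X+Y,\gamma)+B(\alpha,\beta)+B(\alpha,\gamma)+B(\beta,\gamma).$$
Since $E_a+\theta a=X+Y$,
$$(w_{X,\alpha}w_{Y,\beta})w_{Z,\gamma}=q^s\sum_{a,c}q^{h(a,Z[1])}\,w_{E_c,\,\alpha+\beta+\gamma+[a]+[c]}.$$
By reciprocity, $h(\alpha,E_b[1])+h(\theta\alpha,b)=h(\alpha,(Y+Z)[1])$. Hence
$$w_{X,\alpha}(w_{Y,\beta}w_{Z,\gamma})=q^s\sum_{b,d}q^{h(X,b)}\,w_{E_d,\,\alpha+\beta+\gamma+[b]+[d]}.$$
These agree by Lemma 3.1. The unit property is immediate. ∎

## 4. Reducing the Cartan part

Let $R=\theta(G)\subset P$. By reciprocity, $B(\alpha,\beta)$ depends only on $\theta\alpha$ and $\theta\beta$, so it is a form on $R$. Call any biadditive extension $\tau:P\times P\to\mathbb R$ a *regularization*. Extensions exist by linear algebra. For $\alpha\in G$ put
$$\ell_\alpha(W)=h(\alpha,W[1])-\tau(\theta\alpha,W),\qquad r_\alpha(W)=h(W,\alpha)-\tau(W,\theta\alpha).$$
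By Lemma 2.2, these functions all vanish on $R$ precisely when $\tau$ is a regularization. This proves the first assertion of Theorem B.

It is useful to allow other Cartan groups. Let $\Gamma$ be an abelian group with homomorphisms
$$G\xrightarrow{\kappa}\Gamma\longrightarrow\mathfrak h$$
whose composite is $\alpha\mapsto(\ell_\alpha,r_\alpha)$. Denote the second map also by $\gamma\mapsto(\ell_\gamma,r_\gamma)$. Let $\mathbf U_{\tau,\kappa}$ have real basis $u_{X,\gamma}$ $(\gamma\in\Gamma)$ and product
$$u_{X,\alpha}u_{Y,\beta}=q^{-\tau(X,Y)+\ell_\alpha(Y)+r_\beta(X)}\sum_{f:X\to Y[1]}u_{E_f,\,\alpha+\beta+\kappa[f]}. \tag{4.1}$$

**Proposition 4.1.** *The product (4.1) is associative. Given a homomorphism $\mu:P\to\Gamma$, put*
$$\tau'(x,y)=\tau(x,y)+\ell_{\mu x}(y)+r_{\mu y}(x),\qquad \kappa'=\kappa-\mu\theta .\tag{4.2}$$
*Then $u_{X,\gamma}\mapsto u_{X,\gamma+\mu X}$ is an isomorphism $\mathbf U_{\tau,\kappa}\to\mathbf U_{\tau',\kappa'}$.*

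*Proof.* The definitions give
$$-\tau(E_a,Z)+\ell_a(Z)=-\tau(X+Y,Z)+h(a,Z[1]),$$
$$-\tau(X,E_b)+r_b(X)=-\tau(X,Y+Z)+h(X,b).$$
So the exponents in the two bracketings of $u_{X,\alpha}u_{Y,\beta}u_{Z,\gamma}$ are $s+h(a,Z[1])$ and $s+h(X,b)$, where
$$s=-\tau(X,Y)-\tau(X,Z)-\tau(Y,Z)+\ell_\alpha(Y+Z)+\ell_\beta(Z)+r_\beta(X)+r_\gamma(X+Y).$$
Lemma 3.1 gives associativity.

For the second assertion, substitute in (4.1). The exponents agree by the definition of $\tau'$. The labels agree because $\mu(X+Y)+\kappa'[f]=\mu(E_f)+\kappa[f]$. ∎

Put $K_\gamma=u_{0,\gamma}$ and $u_X=u_{X,0}$. Then
$$K_\gamma u_{X,\beta}=q^{\ell_\gamma(X)}u_{X,\beta+\gamma},\qquad u_{X,\beta}K_\gamma=q^{r_\gamma(X)}u_{X,\beta+\gamma}. \tag{4.3}$$

**Proof of Theorem B.** Take $\Gamma=\mathfrak h$. Formulas (4.1) and (4.3) give the stated algebra.

Let $\tau'$ be another regularization, so that $\sigma=\tau'-\tau$ vanishes on $R\times R$. Choose a projection $e:P_{\mathbb R}\to R_{\mathbb R}$ and set
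$$\mu(x)=\bigl(\sigma(x,(1-e)(-)),\ \sigma(-,ex)\bigr).$$
Both components vanish on $R$, so $\mu(x)\in\mathfrak h$. Moreover $\ell_{\mu x}(y)+r_{\mu y}(x)=\sigma(x,y)$, and $\mu(\theta\alpha)=(\sigma(\theta\alpha,-),\sigma(-,\theta\alpha))$. Thus (4.2) holds, and Proposition 4.1 supplies the isomorphism. ∎

If $\mathcal C$ is $\mathbb F_q$-linear and $K_0(\mathcal C)\cong\mathbb Z^n$, then $R$ is a direct summand of $P$. The same proof then works with integral $\tau$, Cartan group $\mathbb Z^{2n}$ and coefficients $\mathbb Z[q^{-1}]$.

## 5. When Toën's formula exists

A *Toën weight* is a real function $m$ on isomorphism classes of morphisms $X\to Y[1]$, vanishing when $X=0$ or $Y=0$, such that every octahedron satisfies
$$m(a)+m(c)-h(a,Z[1])=m(b)+m(d)-h(X,b). \tag{5.1}$$
By Lemma 3.1, the product $u_Xu_Y=\sum_fq^{m(f)}u_{E_f}$ is then associative.

**Proof of Theorem C.** *Necessity.* Fix $f:X\to Y[1]$ and an object $W$. Let $f':X\to(Y\oplus W)[1]$ and $f'':X\oplus W\to Y[1]$ extend $f$ by zero. Write $m_0(A,A')$ for the weight of the zero map $A\to A'[1]$.

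The triples $(X,Y,W)$, $(X,W,Y)$ and $(W,X,Y)$ carry the octahedra $(f,0,0,f')$, $(0,0,f'',f')$ and $(0,f,f'',0)$, respectively. They give
$$\begin{aligned}
m(f)+m_0(E_f,W)-h(f,W[1])&=m_0(Y,W)+m(f'),\\
m_0(X,W)+m(f'')&=m_0(W,Y)+m(f'),\\
m_0(W,X)+m(f'')&=m(f)+m_0(W,E_f)-h(W,f).
\end{aligned}$$
Put $\epsilon(A)=m_0(A,W)-m_0(W,A)$. The alternating sum of the three equations is
$$\phi(f,W)=\epsilon(E_f)-\epsilon(X)-\epsilon(Y).$$
Taking $f=0$ shows that $\epsilon$ is additive on direct sums. Hence $\phi(\alpha,W)=-\epsilon(\theta\alpha)$, which vanishes on $\ker\theta$.

*Sufficiency.* Write $P_{\mathbb R}=R_{\mathbb R}\oplus R'$. By hypothesis we may define a regularization by $\tau(\theta\alpha,y)=\phi(\alpha,y)$ and $\tau(y,-)=0$ for $y\in R'$. Then $\ell_\alpha-r_\alpha$ vanishes on $R'$ and on $R$, so $\ell=r$. Put
$$m(f)=-\tau(X,Y)-\ell_f(X+Y).$$
With $\xi=[a]+[c]=[b]+[d]$, both sides of (5.1) equal
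$$-\tau(X,Y)-\tau(X,Z)-\tau(Y,Z)-\ell_\xi(X+Y+Z).$$

*The three cases.* Let $\nu\in\ker\theta$. By reciprocity, $h(\nu,-)$ and $h(-,\nu)$ belong to $V$. In particular they change sign under the shift.

1. Write $\nu=\sum\pm[f_j]$. Let $T$ be the direct sum of $W$ and all sources and targets of the $f_j$. Choose $n$ with $\operatorname{Hom}(T,T[n])=0$. Then $h(\nu,W[n])=h(W[-n],\nu)=0$, so $\phi(\nu,W)=0$.
2. Here $V=0$.
3. Serre duality gives $h(W,\nu)=h(\nu,\mathbb SW)$, which equals $h(\nu,W[1])$ by hypothesis.

*Even period.* Suppose the period is $2n$. Since $\theta[1_X]=X+X[-1]$, the element $\nu_X=\sum_{i=0}^{2n-1}(-1)^i[1_{X[i]}]$ lies in $\ker\theta$. Directly from the definition,
$$\phi(\nu_X,W)=-(X|W),\qquad (X|W):=\sum_{i=0}^{2n-1}(-1)^i\bigl(h(X,W[i])+h(W,X[i])\bigr). \tag{5.2}$$
The form $(\,|\,)$ is the symmetrized Euler form. ∎

**The classical formulas.** Sequence (2.1) gives
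$$h(W,\theta f)=h(W,f)+h(W[1],f),\qquad h(\theta f,W)=h(f,W)+h(f,W[1]).\tag{5.3}$$
In the homologically finite case take $\tau(X,Y)=\sum_{i\ge0}(-1)^ih(X[i],Y)$. By (5.3) the sums telescope, and $\ell=r=0$. We obtain Toën's algebra in the normalization of [KS].

For odd period $t$, including $t=1$, the same happens with $\tau(X,Y)=\frac12\sum_{i=0}^{t-1}(-1)^ih(X[i],Y)$; compare [XC]. In the odd Calabi–Yau case we do not claim that our weights coincide with those displayed in [GH].

## 6. Root categories: proof of Theorem D

Put $v=\sqrt q$, $\langle A,B\rangle=\dim\operatorname{Hom}(A,B)-\dim\operatorname{Ext}^1(A,B)$, and $(A,B)=\langle A,B\rangle+\langle B,A\rangle$.

We use the standard description of the triangulated root category $\mathcal C=D^b(\mathcal B)/[2]$ (see [PX1, Ke, LP]). The projection from $D^b(\mathcal B)$ is exact. Even and odd homology $X\mapsto X_0,X_1$ are cohomological functors, and $X\cong X_0\oplus X_1[1]$. For $W\in\mathcal B$ there is a natural exact sequence
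$$0\to\operatorname{Ext}^1(W,X_1)\to\operatorname{Hom}_{\mathcal C}(W,X)\to\operatorname{Hom}(W,X_0)\to0,\tag{6.1}$$
and a dual one. We identify $K_0(\mathcal C)=K_0(\mathcal B)$ by $\bar X=\bar X_0-\bar X_1$.

### Step 1: a regularization

For $f:X\to Y[1]$ let $I_0=\operatorname{im}(X_0\to Y_1)$ and $I_1=\operatorname{im}(X_1\to Y_0)$. Take $\Gamma=K_0(\mathcal B)$ and define
$$\tau(X,Y)=\sum_{i=0,1}\bigl(h(X_i,Y_i)-\tfrac12\langle X_i,Y_i\rangle\bigr),\qquad \kappa[f]=\bar I_1-\bar I_0,$$
$$\ell_\gamma=\tfrac12\langle\gamma,-\rangle,\qquad r_\gamma=-\tfrac12\langle-,\gamma\rangle .$$
The map $\kappa$ is a homomorphism because homology extends to an exact functor on $\mathcal A$.

We claim that $r_f=r_{\kappa[f]}$ and $\ell_f=\ell_{\kappa[f]}$. By shift invariance it suffices to evaluate on $W\in\mathcal B$. Write $E=E_f$. In view of the exact sequence $0\to I_1\to Y_0\to E_0\to X_0\to I_0\to0$, the claims read
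$$h(W,f)=h(W,X_0+Y_0-E_0)-\langle W,I_1\rangle,$$
$$h(f,W[1])=h(X_0+Y_0-E_0,W)-\langle I_0,W\rangle .$$
They are dual, so we prove the first.

Let $M=\ker\operatorname{Hom}(W,f)=\operatorname{im}\operatorname{Hom}(W,p_f)$. By (6.1), the image of $M$ in $\operatorname{Hom}(W,X_0)$ is the image of $\operatorname{Hom}(W,E_0)$. It has dimension $h(W,E_0)-h(W,Y_0/I_1)$.

The intersection $M\cap\operatorname{Ext}^1(W,X_1)$ is the kernel of $\operatorname{Ext}^1(W,X_1)\to\operatorname{Ext}^1(W,Y_0)$. Since $\mathcal B$ is hereditary, this map has the same rank as $\operatorname{Ext}^1(W,I_1)\to\operatorname{Ext}^1(W,Y_0)$, namely
$$\rho=h(W,Y_0)-h(W,Y_0/I_1)-\langle W,I_1\rangle.$$
So $M$ has codimension $h(W,X_0)-h(W,E_0)+h(W,Y_0/I_1)+\rho$, which is the claim.

Thus $\tau$ is a regularization and $\mathbf U_{\tau,\kappa}$ is defined. By (4.1), extending its Cartan group along $\Gamma\to\mathfrak h$ gives $\mathbf U(\mathcal C)$.

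### Step 2: the Drinfeld double

Write $x_A^\pm=|\operatorname{Aut}A|\,[A]^\pm$. The reduced double $\mathbf D(\mathcal B)$ is the algebra generated by the $x^\pm_A$ and the group algebra of $K_0(\mathcal B)$, with $x_0^\pm=1$ and the following relations (see [BP, §2]):
$$K_\gamma x_A^\pm=v^{\pm(\gamma,A)}x_A^\pm K_\gamma,\qquad x_A^\pm x_B^\pm=\frac{v^{\langle A,B\rangle}}{|\operatorname{Hom}(A,B)|}\sum_{\xi\in\operatorname{Ext}^1(A,B)}x^\pm_{E_\xi},$$
$$\sum_{g:B\to A}v^{\langle\operatorname{im}g,B-A\rangle}K_{\operatorname{im}g}\,x^+_{\operatorname{cok}g}x^-_{\ker g}=\sum_{g:A\to B}v^{\langle\operatorname{im}g,A-B\rangle}K_{-\operatorname{im}g}\,x^-_{\operatorname{cok}g}x^+_{\ker g}.\tag{6.2}$$

Send $x_A^+\mapsto u_A$, $x_A^-\mapsto u_{A[1]}$ and $K_\gamma\mapsto K_\gamma$. The first two relations follow at once from (4.1) and (4.3). Also
$$u_Au_{B[1]}=\sum_{g:A\to B}u_{\ker g\oplus(\operatorname{cok}g)[1],\,-\operatorname{im}g},\qquad u_{B[1]}u_A=\sum_{g:B\to A}u_{\operatorname{cok}g\oplus(\ker g)[1],\,\operatorname{im}g}.\tag{6.3}$$

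Substitute these in (6.2). The powers of $v$ cancel by (4.3), and each side becomes a sum over pairs $(g,\ g':\operatorname{cok}g\to\ker g)$. On either side, such a pair amounts to filtrations $A'\subset A''\subset A$ and $B'\subset B''\subset B$, together with isomorphisms $B/B''\cong A'$ and $A/A''\cong B'$. On either side its contribution is
$$u_{A''/A'\oplus(B''/B')[1],\ \bar A'-\bar B'}.$$
Hence (6.2) holds, and we have a homomorphism $\mathbf D(\mathcal B)\to\mathbf U_{\tau,\kappa}$.

For $f\neq0$ we have $h(X,f)>0$, so (5.3) gives
$$h(E_f,E_f)\le h(X+Y,E_f)<h(X+Y,X+Y).$$
We may therefore use induction on $|\operatorname{End}_{\mathcal C}(A\oplus B[1])|$. By (6.2), each $x_B^-x_A^+$ can be reordered, so the elements $K_\gamma x_A^+x_B^-$ span $\mathbf D(\mathcal B)$. By (6.3), their images are triangular with respect to the basis $u_{X,\gamma}$, with nonzero diagonal coefficients, so they form a basis. Thus $\mathbf D(\mathcal B)\cong\mathbf U_{\tau,\kappa}$, which proves part 1.

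### Step 3: derived invariance

Use the equivalence to regard $\mathcal B$ and $\mathcal B'$ as hearts of one category $\mathcal D$. This identifies the root categories with their shifts. By §2 it also identifies the objects $E_f$. Primes denote data attached to $\mathcal B'$.

Define a $K_0(\mathcal D)$-valued function $j$ on objects of $\mathcal D$, additive on direct sums, by $j(A[i])=(-1)^i\,i\,\bar A$ for $A\in\mathcal B$. Since $j(X[2])=j(X)+2\bar X$, the difference $\mu=j'-j$ descends to $P$. We verify (4.2).

First, let $c_n=(1-n)/2$ for even $n$ and $c_n=n/2$ for odd $n$. Then
$$\tau(X,Y)-\tfrac12\langle jX,Y\rangle+\tfrac12\langle X,jY\rangle=\sum_nc_n\dim\operatorname{Hom}_{\mathcal D}(X,Y[n]).$$
Indeed, for $X=A[i]$, $Y=B[k]$ and $s=i-k$, both sides equal $c_s\dim\operatorname{Hom}(A,B)+c_{s+1}\dim\operatorname{Ext}^1(A,B)$. The right side does not depend on the heart. This proves the first identity of (4.2).

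Second, let $f:X\to Y[1]$ be a morphism of $\mathcal D$, and put $J_i=\operatorname{im}H^{-i}(f)$. The long exact cohomology sequence gives
$$j(X+Y-E_f)=\sum_i(-1)^i\,i\,(\bar J_i+\bar J_{i+1})=\sum_i(-1)^i\bar J_i=-\kappa[f].$$
So $\kappa'=\kappa-\mu\theta$ on classes of morphisms of $\mathcal D$.

These classes generate $G$. Indeed, a quotient of $X_0\oplus X_1[1]$ in $\mathcal A$ is an extension of a quotient of $X_1[1]$ by a quotient of $X_0$. Moreover, every morphism of $\mathcal C$ with source in $\mathcal B$ or $\mathcal B[1]$ lifts to $\mathcal D$, because $\operatorname{Hom}_{\mathcal C}(A,Z)=\operatorname{Hom}_{\mathcal D}(A,Z_0\oplus Z_1[1])$.

Proposition 4.1 now gives $\mathbf D(\mathcal B)\cong\mathbf D(\mathcal B')$. ∎

Explicitly, if $A\cong A'[n]$ with $A\in\mathcal B$ and $A'\in\mathcal B'$, the isomorphism sends $u_A$ to $v^{n\langle A,A\rangle}u_{A'[n]}K_{n\bar A}$. This is the formula of Schiffmann and Cramer.

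## 7. Frobenius models and the classical limit

### Semi-derived Hall algebras

Let $\mathcal C$ be the stable category of an idempotent complete Frobenius category $\mathcal F$ with finite Hom sets. Put $H=\log_q|\operatorname{Hom}_{\mathcal F}|$. The split Grothendieck group of $\mathcal F$ is $P\oplus Q$, where $Q$ is generated by the projectives and $P$ by the objects without projective summands.

For $X,Y$ without projective summands, the conflation of class $f:X\to Y[1]$ has middle term $E_f\oplus\pi_f$, with $\pi_f$ projective. The semi-derived Hall algebra [Go] has basis $[X+\gamma]$, $\gamma\in Q$, and product
$$[X+\gamma][Y+\gamma']=q^{-H(X+\gamma,Y+\gamma')}\sum_f[E_f+\gamma+\gamma'+\pi_f].$$
Up to a twist, Bridgeland's algebra is the case of 2-periodic complexes of projectives.

Grade $\mathcal H(\mathcal C)$ by $\deg w_{X,\alpha}=X+\theta\alpha\in P$.

**Proposition 7.1.** *The rule $[f]\mapsto\pi_f$ defines a homomorphism $\pi:G\to Q$. After twisting $\mathcal H(\mathcal C)$ by $q^{-H(\deg,\deg)}$, the map $w_{X,\alpha}\mapsto[X+\pi\alpha]$ is an algebra homomorphism. Its image and the elements $[\gamma]$ generate the semi-derived Hall algebra.*

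*Proof.* The conflation gives a finite projective resolution of $\operatorname{im}f$, regarded as a functor on $\mathcal F$. Its Euler class $\theta f-\pi_f$ is additive on short exact sequences, so $\pi$ is well defined. The long exact Ext sequences give, for $W\in\mathcal F$,
$$h(W,\alpha)=H(W,\theta\alpha-\pi\alpha),\qquad h(\alpha,W[1])=H(\theta\alpha-\pi\alpha,W).$$
Therefore
$$H(X+\theta\alpha,Y+\theta\beta)-H(X+\pi\alpha,Y+\pi\beta)=h(X+\theta\alpha,\beta)+h(\alpha,Y[1]),$$
which is the exponent in Theorem A. The generation statement is clear. ∎

### The Peng–Xiao brackets

Let $\mathcal C$ be $\mathbb F_q$-linear and idempotent complete. Then $\mathcal H(\mathcal C)$ is defined over $\mathbb Z[q^{-1}]$. Let $\mathcal O$ be its reduction to $\Lambda=\mathbb Z/(q-1)$, and write $t_\alpha=w_{0,\alpha}$ and $w_X=w_{X,0}$.

The group $\mathbb F_q^\times$ acts freely on nonzero morphisms, preserving $E_f$ and $[f]$. So only $f=0$ contributes to the product in $\mathcal O$. Hence $\mathcal O$ is the polynomial ring over $\Lambda[G]$ in the $w_X$ with $X$ indecomposable. Commutators divided by $q-1$ give a Poisson bracket:
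$$\{t_\alpha,t_\beta\}=\phi(\alpha,\theta\beta)\,t_{\alpha+\beta},\qquad\{t_\alpha,w_X\}=\phi(\alpha,X)\,t_\alpha w_X,$$
$$\{w_X,w_Y\}=\sum_{f\in\mathbb P\operatorname{Hom}(X,Y[1])}t_{[f]}w_{E_f}-\sum_{g\in\mathbb P\operatorname{Hom}(Y,X[1])}t_{[g]}w_{E_g}.$$

Now suppose $[2]\cong\mathrm{id}$. By (2.1), the map $X\mapsto\nu_X=[1_X]-[1_{X[1]}]$ is a homomorphism $K_0(\mathcal C)\to\ker\theta$. Call its image $N$. Let $\mathfrak m\subset\mathcal O$ be the ideal generated by the $w_X$ with $X\neq0$ and the $t_\nu-1$ with $\nu\in N$. Let $\mathfrak n$ be generated by $\mathfrak m$ and all $t_\alpha-1$.

For indecomposable $X,Y,L$, put $d_X=\dim\operatorname{End}X/\operatorname{rad}\operatorname{End}X$, and let $n_{XY}^L$ be the number of $f\in\mathbb P\operatorname{Hom}(X,Y[1])$ with $E_f\cong L$. Let $F_{XY}^L$ be the Peng–Xiao number, which counts the $\operatorname{Aut}X\times\operatorname{Aut}Y$-orbits of triangles $Y\to L\to X\to Y[1]$.

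**Proposition 7.2.** *The Poisson bracket makes $\mathfrak m/\mathfrak{nm}=(N\otimes\Lambda)\oplus\bigoplus_{X\text{ indec.}}\Lambda w_X$ a Lie algebra, with*
$$[\nu_X,\nu_Y]=0,\qquad[\nu_X,w_Y]=-(X|Y)\,w_Y,$$
$$[w_X,w_Y]=\sum_{L\text{ indec.}}(n_{XY}^L-n_{YX}^L)\,w_L+\delta_{Y,X[1]}\,d_X\nu_X .$$
*Moreover $d_L\,n_{XY}^L\equiv d_Xd_YF_{XY}^L\pmod{q-1}$. Thus these are the brackets of [PX2, Hu], written for their Cartan elements $h_X$ and for $d_X$ times their root vectors.*

*Proof.* Terms with $E_f=0$ occur in $\{w_X,w_Y\}$ only when $Y\cong X[1]$. Since $|\operatorname{Aut}X|/(q-1)\equiv d_X$, they contribute
$$d_X\bigl(t_{[1_X]}-t_{[1_{X[1]}]}\bigr)=d_X\,t_{[1_{X[1]}]}(t_{\nu_X}-1)\in\mathfrak m.$$
Also $\{t_\alpha,t_\nu\}=0$ for $\nu\in N$. Thus $\{\mathcal O,\mathfrak m\}\subset\mathfrak m$, and by the Leibniz rule the bracket descends to $\mathfrak m/\mathfrak{nm}$. Identifying $\nu$ with the class of $t_\nu-1$ and using (5.2) gives the formulas.

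For the congruence, let $\mathcal W$ be the set of triangles $Y\to L\to X\to Y[1]$. All three maps are nonzero, since the vertices are indecomposable. The stabilizer of a triangle, in $\operatorname{Aut}L$ or in $\operatorname{Aut}X\times\operatorname{Aut}Y$, consists of elements $1+z$ with $z$ subject to linear conditions. These conditions make each component of $z$ annihilate a nonzero map, so $z$ is radical. Hence every stabilizer has order a power of $q$.

The $\operatorname{Aut}L$-orbits correspond to the maps $f$ with $E_f\cong L$, and the stabilizer order is unchanged by scaling $f$. Computing $|\mathcal W|/(q-1)^2$ modulo $q-1$ by the two actions gives $d_Ln_{XY}^L$ and $d_Xd_YF_{XY}^L$, respectively. ∎

## References

* [Br] T. Bridgeland, *Quantum groups via Hall algebras of complexes*, Ann. of Math. 177 (2013).
* [BP] I. Burban, D. Perniok, *Double Hall algebras and derived equivalences revisited*, arXiv:2608.24331.
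* [CLR] J. Chen, M. Lu, S. Ruan, *Derived Hall algebras of root categories*, Israel J. Math.
* [Cr] T. Cramer, *Double Hall algebras and derived equivalences*, Adv. Math. 224 (2010).
* [FJS] F. Fedele, P. Jørgensen, A. Shah, *The index with respect to a contravariantly finite subcategory*, arXiv:2401.09291.
* [FZ] C. Fu, H. Zhang, *Acyclic quantum cluster algebras via Hall algebras associated to cluster categories*, arXiv:2609.14388.
* [Go] M. Gorsky, *Semi-derived and derived Hall algebras for stable categories*, arXiv:1409.6798.
* [GH] M. Gorsky, F. Haiden, *Counting in Calabi–Yau categories, with applications to Hall algebras and knot polynomials*, arXiv:2409.10154.
* [He] A. Heller, *Stable homotopy categories*, Bull. Amer. Math. Soc. 74 (1968).
* [Hu] A. Hubery, *From triangulated categories to Lie algebras: a theorem of Peng and Xiao*, arXiv:math/0502403.
* [Ke] B. Keller, *On triangulated orbit categories*, Doc. Math. 10 (2005).
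* [KS] M. Kontsevich, Y. Soibelman, *Stability structures, motivic Donaldson–Thomas invariants and cluster transformations*, arXiv:0811.2435.
* [LP] M. Lu, L. Peng, *Semi-derived Ringel–Hall algebras and Drinfeld double*, Adv. Math. 383 (2021).
* [Ne] A. Neeman, *Triangulated Categories*, Ann. of Math. Studies 148 (2001).
* [PX1] L. Peng, J. Xiao, *Root categories and simple Lie algebras*, J. Algebra 198 (1997).
* [PX2] L. Peng, J. Xiao, *Triangulated categories and Kac–Moody algebras*, Invent. Math. 140 (2000).
* [To] B. Toën, *Derived Hall algebras*, Duke Math. J. 135 (2006).
* [Xi] J. Xiao, *Drinfeld double and Ringel–Green theory of Hall algebras*, J. Algebra 190 (1997).
* [XX] J. Xiao, F. Xu, *Hall algebras associated to triangulated categories*, Duke Math. J. 143 (2008).
* [XC] F. Xu, X. Chen, *Hall algebras for odd periodic triangulated categories*, arXiv:1001.4353.
* [Zh] H. Zhang, *Hall algebras associated to root categories*, arXiv:2210.12351.
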